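\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\wt}{\operatorname{wt}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}

\title[Nagata's automorphism]{Nagata's automorphism is wild in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Nagata's automorphism of the polynomial ring in three variables is wild over every field. In characteristic zero this is the theorem of Shestakov and Umirbaev. Our proof is self-contained and covers all characteristics, including $2$, $3$ and $5$. It rests on a characteristic-free description of the degrees occurring in a subalgebra with two generators.

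\medskip
\noindent{\bf Keywords:} Polynomial automorphisms, Nagata's conjecture, positive characteristic, key polynomials, modular invariants.\\
{\bf AMS Classification:} 14R10, 13F20, 13A50
\end{abstract}

\maketitle

\section{Introduction}

Changes of coordinates are used throughout algebra and geometry, and it is natural to ask whether all of them are built from the obvious ones. Let $\kk$ be a field of arbitrary characteristic. An automorphism of $\kk[x_1,\ldots,x_n]$ is \emph{affine} if it sends each variable to a polynomial of total degree one. It is \emph{elementary} if it adds to one variable a polynomial in the others, and fixes the rest.

\begin{Def}
An automorphism is \emph{tame} if it is a product of affine and elementary automorphisms, and \emph{wild} otherwise.
\end{Def}

In two variables every automorphism is tame, by Jung \cite{Jung} and van der Kulk \cite{Kulk}. In 1972 Nagata \cite{Nagata} conjectured that the automorphism
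\[
\mathcal N=(x-2y\Delta-z\Delta^2,\; y+z\Delta,\; z),\qquad \Delta=xz+y^2,
\]
of $\kk[x,y,z]$ is wild. Thirty years later Shestakov and Umirbaev \cite{SU1,SU2} proved this in characteristic zero. Their argument has since been clarified by Kuroda \cite{Kuroda08,Kuroda10}, V\'en\'ereau \cite{Venereau} and Lamy \cite{Lamy}.

The restriction on the characteristic enters at the very first step. If $f^a$ and $g^b$ have the same leading term, one bounds the degree of $f^a-g^b+\cdots$ from below by differentiating with respect to $f$. In characteristic $p$ the expected leading term of the derivative may be zero. Very recently Kuroda \cite{Kuroda26} took up the conjecture in positive characteristic. We have seen that work only in part. Our understanding is that it settles the case $p\ge7$, and that $p=2,3,5$ remained open. Nothing from it is used here.

Our way round the difficulty has a parallel in the work of Elmer and Kohls \cite{ElmerKohls} on the Weitzenb\"ock derivations $D_n$. (In characteristic zero, $\mathcal N$ is the exponential of $D_2$ multiplied by its quadratic invariant, up to scaling.) The standard local slice for $D_n$ gives no information where its image vanishes. Elmer and Kohls therefore keep a whole family of local slices, and on each stratum use a member whose image is nonzero there. Our treatment of the Jacobian derivation of a system of relations is analogous. Rather than applying it to one preferred generator, we apply it to all of them. Whatever the characteristic, at least one of the results has the expected leading term.

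The paper has the following plan. Section 2 fixes the language and states the results. Section 3 contains the two degree estimates on which everything depends, and an application to modular invariant theory. The main proof is in Section 4. It uses some numerical lemmas, which are postponed to Section 5.

\section{Background and statement of results}

Let $R=\kk[x,y,z]$. Fix real weights $2>w_x>w_y>w_z>1$ which are linearly independent over $\QQ$, and let $\deg$ be the weighted degree. Polynomials of the same degree have proportional leading terms, and only finitely many degrees lie below any bound. Write $\Gamma(f,g)$ for the set of degrees of nonzero elements of $\kk[f,g]$.

We use the language of Lamy \cite{Lamy}. A \emph{coordinate system} is a triple $(f,g,h)$ generating $R$. Its \emph{vertex} $v=[f,g,h]$ is the vector space spanned by $1,f,g,h$. The nonconstant elements of $v$ have three degrees $d_1>d_2>d_3$. We call $(d_1,d_2,d_3)$ the \emph{type} of $v$ and $|v|=d_1+d_2+d_3$ its \emph{height}. We have $|v|\le\deg f+\deg g+\deg h$, with equality if these degrees are distinct.

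A \emph{line} of $v$ is a three-dimensional subspace $[f,g]$ containing $1$. Two of the $d_i$ occur in it, and the third is its \emph{complementary degree}. The \emph{minimal line} consists of the elements of degree at most $d_2$. Two vertices are \emph{adjacent} if they have a line in common. The vertices which share the line $[f,g]$ with $[f,g,h]$ are the $[f,g,h']$ with $h'\in h+\kk[f,g]$. The elements of least degree in this coset are those with $\deg h'\notin\Gamma(f,g)$, and we call them \emph{reduced}. The vertex of a tame automorphism is joined to $v_0=[x,y,z]$ by a chain of adjacent vertices.

A \emph{descent} from $v$ is an adjacent vertex $u\ne v$ with $|u|\le|v|$. It is \emph{strict} if $|u|<|v|$. We need one further kind of move.

\begin{Def}
A coordinate system $(f,g,h)$ is \emph{special} if for some $\delta>0$
\[
\deg f=3\delta,\qquad \deg g=2\delta,\qquad \delta<\deg h\le\tfrac32\delta,
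\]
and some $h'\in h+\kk[f,g]$ has $\deg h'\le\delta$. In that case, for every $f_1\in f+\kk[g,h]$ with $\deg f_1\le3\delta$, we say that there is a \emph{detour} from $[f_1,g,h]$ to $[f,g,h']$. A vertex is \emph{reducible} if a finite sequence of strict descents and detours leads from it to $v_0$.
\end{Def}

Detours lower the height, as we show in Lemma \ref{special}. They take the place of the reductions of types II--IV in \cite{SU2}. Our main results hold over every field $\kk$.

\begin{Theorem}\label{main}
The vertex of every tame automorphism of $R$ is reducible.
\end{Theorem}

\begin{Theorem}\label{wild}
Nagata's automorphism is wild.
\end{Theorem}

\begin{Theorem}\label{relative}
An automorphism $(f,g,z)$ of $R$ is tame if and only if it is a product of affine and elementary automorphisms which fix $z$.
\end{Theorem}

The induction in Section 4 follows the general scheme of \cite{SU2,Kuroda10,Lamy}. The differences lie in Proposition \ref{keys}, which replaces the Shestakov--Umirbaev inequality, and in Corollary \ref{two}, which replaces their comparison of three Poisson brackets. These require the new case analysis of Section 5.

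\section{The degrees in a subalgebra with two generators}

In this section $R$ may be a polynomial ring in any number $n$ of variables, and $\deg$ may come from any monomial order. It then takes values in a totally ordered group $\ZZ^n$. The degree of Section 2 is a special case. We extend $\deg$ to differential forms by giving the differential of a variable the degree of that variable. Thus $\deg df\le\deg f$, the degree is subadditive for $\wedge$, and nonzero $2$-forms and $3$-forms have positive degree.

Let $g_0,\ldots,g_j\in R\setminus\kk$ have degrees $\delta_0,\ldots,\delta_j$, and give the variable $T_l$ weight $\delta_l$. The \emph{top part} of $\rho\in\kk[T_0,\ldots,T_j]$ is its part of greatest weight $\wt\rho$. Write $\rho(g)=\rho(g_0,\ldots,g_j)$. Then $\deg\rho(g)\le\wt\rho$, with equality if the top part is a single term.

\begin{Def}
We call $\rho$ a \emph{relation} if its top part has exactly two terms $cT^\alpha+c'T^\beta$ and $\deg\rho(g)<\wt\rho$. Its \emph{vector} is $\pm(\alpha-\beta)$ and its \emph{drop} is $\wt\rho-\deg\rho(g)$.
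\end{Def}

\begin{Lemma}\label{minor}
Let $\rho_1,\ldots,\rho_j$ be relations whose vectors are linearly independent over $\kk$. Let $J_a$ be the minor of the matrix $\big((\partial\rho_i/\partial T_l)(g)\big)$ which omits the column $l=a$. Then for at least one $a$,
\[
\deg J_a=\sum_{i=1}^j\wt\rho_i-\sum_{l\ne a}\delta_l .
\]
\end{Lemma}

\begin{proof}
Let $\rho_i$ have top part $cT^\alpha+c'T^\beta$, and let $m_i$ be the leading term of $cg^\alpha$. The leading term of $c'g^\beta$ is $-m_i$. Hence $g_l\,(\partial\rho_i/\partial T_l)(g)$ equals $(\alpha_l-\beta_l)m_i$ plus terms of degree less than $\wt\rho_i$. Choose $a$ so that the corresponding minor of the matrix of vectors is nonzero in $\kk$.
\end{proof}

Given a coordinate system $(f,g,h)$ of $\kk[x,y,z]$, we identify each element of this ring with its expression as a polynomial in $f,g,h$. We call two relations for $(f,g,h)$ \emph{independent} if the cross product of their vectors has entries with greatest common divisor $1$.

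\begin{Cor}\label{two}
The drops of two independent relations for a coordinate system $(f,g,h)$ have sum less than $\deg f+\deg g+\deg h$.
\end{Cor}

\begin{proof}
Put $(g_0,g_1,g_2)=(f,g,h)$ and take $a$ as in Lemma \ref{minor}. Compare degrees in $d\rho_1\wedge d\rho_2\wedge dg_a=\pm J_a\,df\wedge dg\wedge dh$, noting that $df\wedge dg\wedge dh\ne0$.
\end{proof}

The polynomials in the next result are key polynomials in the sense of MacLane \cite{MacLane}. In characteristic zero, statements of this kind are familiar from Abhyankar and Moh \cite{AM} and Favre and Jonsson \cite{FJ}. The point is that the bound in (b) holds in every characteristic.

For a sequence $g_0,g_1,\ldots$, let $G_i$ be the group generated by $\delta_0,\ldots,\delta_i$, and put
\[
n_i=[G_i:G_{i-1}],\qquad F_j=\sum_{i=1}^j(n_i-1)\delta_i-\delta_0 .
\]
A monomial $g_0^{a_0}\cdots g_j^{a_j}$ is \emph{standard} if $a_i<n_i$ for all $i\ge1$. Different standard monomials have different degrees.

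\begin{Prop}\label{keys}
Let $f,g\in R$ satisfy $df\wedge dg\ne0$. There is a sequence $g_0=g$, $g_1=f$, $g_2,\ldots,g_m$ with $n_m=\infty$, such that for $1\le j<m$ we have $n_j<\infty$ and:
\begin{enumerate}
\item[(a)] $g_{j+1}=g_j^{n_j}-c_jM_j-L_j$. Here $c_j\in\kk^*$, $M_j$ is a standard monomial in $g_0,\ldots,g_{j-1}$ of degree $n_j\delta_j$, and $L_j$ is a linear combination of standard monomials in $g_0,\ldots,g_j$ of smaller degree.
\item[(b)] $F_j<\delta_{j+1}<n_j\delta_j$ and $\delta_{j+1}\notin G_j$.
\end{enumerate}
The standard monomials in $g_0,\ldots,g_m$ form a basis of $\kk[f,g]$.
\end{Prop}

\begin{proof}
Suppose that $g_0,\ldots,g_j$ have been constructed and $n_j<\infty$. For $i\le j$, each $\gamma\in G_i$ can be written as $\sum_{l\le i}a_l\delta_l$ with $a_0\in\ZZ$ and $0\le a_l<n_l$ for $l\ge1$. If $\gamma>F_i$ then $a_0\ge0$, so $\gamma$ is the degree of a standard monomial. Since $n_j\delta_j\in G_{j-1}$ and $n_j\delta_j\ge\delta_j>F_{j-1}$, there are $M_j$ and $c_j$ such that $g_j^{n_j}$ and $c_jM_j$ have the same leading term.

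We claim that every $r=g_j^{n_j}-c_jM_j-L$, with $L$ as in (a), has $\deg r>F_j$. Write $g_{i+1}=P_i(g_0,\ldots,g_i)$ for $i<j$, and $r=P_j(g_0,\ldots,g_j)$, using the given expressions. Put $\rho_i=P_i-T_{i+1}$ for $i<j$ and $\rho_j=P_j$. These are relations of weights $n_i\delta_i$.

Their vectors form a basis of the kernel of the natural map $\ZZ^{j+1}\to G_j$. Indeed, the last nonzero entry of a nonzero kernel element lies in a position $i\ge1$ and is divisible by $n_i$, so the vector of $\rho_i$ removes it. As $G_j$ is torsion-free, the kernel is a direct summand. The vectors are therefore linearly independent over $\kk$, and we may choose $a$ as in Lemma \ref{minor}. It gives $\deg J_a=F_j+\delta_a$.

Now $T_0,T_1,\rho_1,\ldots,\rho_{j-1}$ are coordinates on $\kk[T_0,\ldots,T_j]$ with Jacobian $\pm1$. Computing the Jacobian of $T_a,\rho_1,\ldots,\rho_j$ in these coordinates and substituting $T_l=g_l$ gives
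\[
dg_a\wedge dr=\pm J_a\,dg\wedge df .
\]
Thus $\delta_a+\deg r\ge F_j+\delta_a+\deg(dg\wedge df)$, which proves the claim.

Start with $L=0$. As long as $\deg r\in G_j$, the claim allows us to lower $\deg r$ by subtracting a multiple of a standard monomial. This process stops, and its result is $g_{j+1}$. The groups $G_1\subset G_2\subset\cdots$ increase strictly inside $\ZZ^n$, so we eventually reach $n_m=\infty$.

Finally, $g_{j+1}$ is monic of degree $n_1\cdots n_j$ as a polynomial in $f$ over $\kk[g]$. So the standard monomials with $a_0=0$ are monic in $f$, one of each degree, and they form a $\kk[g]$-basis.
\end{proof}

Suppose that neither of $\deg f$ and $\deg g$ is an integer multiple of the other. Let $\theta(f,g)$ be the least element of $\Gamma(f,g)$ outside $\NN\deg f+\NN\deg g$. It is $\infty$ if the two degrees are linearly independent.

\begin{Cor}\label{first}
Let $df\wedge dg\ne0$, $\deg g=a\delta$ and $\deg f=b\delta$, with $a,b\ge2$ coprime. Call $\phi=g_2=f^a-c_1g^b-\cdots$ the \emph{key} of $(f,g)$.
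\begin{enumerate}
\item[(a)] $\theta(f,g)=\deg\phi$. This is greater than $F_1=(ab-a-b)\delta$ and is not in $\ZZ\delta$.
\item[(b)] An element of $\kk[f,g]$ of degree $d<\theta(f,g)$ is a linear combination of monomials $f^ig^j$ of degree at most $d$.
\item[(c)] Suppose $n_2<\infty$. Then $g_3,\ldots,g_m$ have degree greater than $F_2=F_1+(n_2-1)\theta(f,g)$. So does every element of $\kk[f,g]$ whose degree in $f$ is at least $an_2$.
\end{enumerate}
\end{Cor}

\begin{proof}
We have $0<F_1<F_2<\cdots$, so $\delta_j>F_2>\delta_2$ for $j\ge3$. Now expand in standard monomials. An element whose degree in $f$ is at least $an_2$ must involve some $g_j$ with $j\ge3$.
\end{proof}

Proposition \ref{keys} also has a consequence in invariant theory, which is not needed later. Campbell, Shank and Wehlau \cite{CSW} conjectured the following for elementary abelian groups and proved it in rank at most three. Pierron and Shank \cite{PS} proved it in rank four.

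\begin{Theorem}
Let $\kk$ have characteristic $p>0$ and let $P\subset\operatorname{GL}_3(\kk)$ be a finite $p$-group. Then $\kk[x,y,z]^P$ is a complete intersection.
\end{Theorem}

\begin{proof}
Choose the variables so that $P$ is unitriangular and fixes $x$ and the plane $\kk x+\kk y$. Setting $x=1$ gives an action on $\kk[y,z]$. Let $P_0$ be the stabiliser of $y$, and put $N=\prod_{\gamma\in P_0}\gamma z$ and $g=\prod_{\gamma\in P/P_0}\gamma y$. These groups act by translations, so $\kk[y,z]^{P_0}=\kk[y,N]$ and $\kk[y]^{P/P_0}=\kk[g]$, and $dN\wedge dg\ne0$. Each $\gamma N-N$ is $P_0$-invariant and has lower degree in $z$ than $N$, so it lies in $\kk[y]$. As $P/P_0$ acts freely on the line, some $t\in\kk[y]$ has trace $1$. The trace $f$ of $tN$ is then an invariant in $N+\kk[y]$. Hence $\kk[y,z]^P=\kk[f,g]$, with $df\wedge dg\ne0$.

Apply Proposition \ref{keys} with the graded lexicographic order. The standard monomials in the homogenisations of $g_0,\ldots,g_m$ form a $\kk[x]$-basis of $\kk[x,y,z]^P$. Homogenising (a) gives $m-1$ equations between these $m+2$ generators. Order monomials in the $T_l$ by weight, and then lexicographically with $T_m>\cdots>T_0$. The equations rewrite each $T_j^{n_j}$ in smaller monomials, so they reduce every monomial to standard ones. They therefore generate all relations, and the ring has dimension $3=(m+2)-(m-1)$.
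\end{proof}

\section{Construction of a reduction}

We return to the setting of Section 2. A line $[f,g]$ of a vertex $v$ is \emph{critical} if $\deg f=d_1=s\delta$ and $\deg g=2\delta$ with $s\ge3$ odd, and $\theta(f,g)$ is at most the complementary degree $\eta\delta$. By Corollary \ref{first}(a) we then have $s-2<\eta<s$. Whenever such a number $\delta$ has been fixed we use it as the unit of degree, and so write $\deg f=s$ and $\deg g=2$.

\begin{Lemma}\label{types}
Let $u$ be a descent from $v$, with common line $\ell$. Then either
\begin{enumerate}
\item[(A)] $\ell$ is the minimal line of $v$,
\end{enumerate}
or $\ell=[f,g]$, $v=[f,g,h]$ and $u=[f,g,h-\Phi]$, where $\deg f=d_1$, $\{\deg g,\deg h\}=\{d_2,d_3\}$, $\Phi\in\kk[f,g]$, $\deg\Phi\le\deg h$, and one of the following holds:
\begin{enumerate}
\item[(B)] $\Phi\in\kk[g]$ and $2\deg g\le\deg h$;
\item[(C)] $\deg f$ is a multiple of $\deg g$;
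\item[(D)] $\ell$ is critical.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose $\ell$ is not minimal. We can choose $f,g,h$ as stated, and $\Phi$ so that $h-\Phi$ has the complementary degree of $\ell$ in $u$. Then $|u|\le|v|$ gives $\deg\Phi\le\deg h<\deg f$. If $\Phi\in\kk[g]$, then $u\ne v$ gives (B). Suppose $\Phi\notin\kk[g]$ and (C) fails. The degrees of $f$ and $g$ cannot be linearly independent, and Corollary \ref{first}(b) gives $\theta(f,g)\le\deg\Phi$. In the notation of that corollary, $ab-a-b<b$ with $a<b$, which forces $a=2$.
\end{proof}

Consequently, a reducible vertex other than $v_0$ has one of these properties:
\begin{enumerate}
\item[(R1)] $d_1\in\Gamma(g,h)$, where $[g,h]$ is the minimal line;
\item[(R2)] $d_2$ is a multiple of $d_3$;
\item[(R3)] it has a critical line $[f,g]$ whose complementary degree lies in $\Gamma(f,g)$;
\item[(R4)] there is a detour from it to a reducible vertex.
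\end{enumerate}
If (R1)--(R3) fail, there is no strict descent at all.

\begin{Def}
A coordinate system $(f,g,h)$ is \emph{cuspidal} if, in a suitable unit, its degrees are $(s,2,\eta)$ with $s\ge3$ odd, $s-2<\eta<s$ and $\eta\ne s-1$, and $\theta=\theta(f,g)$ satisfies
\[
\theta\le\tfrac32\ \text{ if }\eta\le\tfrac32,\qquad \theta\le\max(\eta,s-\tfrac12)\ \text{ if }\eta>\tfrac32 .
\]
\end{Def}

In particular, a critical line with $\eta\ne s-1$ gives a cuspidal system. The lemmas of Section 5 describe these systems. Their proofs do not use the rest of the present section.

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to show that every vertex $u$ adjacent to a reducible vertex $v$ is reducible. We use induction on $\mu=|v|$, so we assume:
\begin{equation}\tag{H}
\text{every vertex adjacent to a reducible vertex of height $<\mu$ is reducible.}
\end{equation}
If $|u|>\mu$, then $v$ is a strict descent from $u$ and we are done. So let $u$ be a descent from $v$. There are none from $v_0$, because polynomials of degree less than $2$ are affine. Thus $v$ has a first step, a strict descent or a detour, to a reducible vertex of height less than $\mu$. We begin with two observations.

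(i) \emph{If some strict descent of type (A) or (B) is reducible, then so are all descents of these types.} Write $v=[f,g,h]$ with $\deg g<\deg h<\deg f$. Every such descent has the form $[f_i,g,h_i]$ with
\[
f_i\in f+\kk[g,h],\quad h_i\in h+\kk[g],\quad \deg f_i\le\deg f,\quad \deg h_i\le\deg h .
\]
Let $[f_1,g,h_1]$ be the reducible one, with one of the two inequalities strict, and let $[f_2,g,h_2]$ be any other. Both are adjacent to $[f_1,g,h_2]$ and to $[f_2,g,h_1]$. One of these has height less than $\mu$, so two applications of (H) prove the assertion.

(ii) Let $u=[f,g,h']$ be a descent of type (C). Choose $f'=f-cg^j$ of smaller degree than $f$, and put $v_1=[f',g,h]$ and $u_1=[f',g,h']$. Both have height less than $\mu$. The vertex $v_1$ is a strict descent of type (A), and $u_1$ is adjacent to $v_1$ and to $u$. By (H), if $v_1$ is reducible then so is $u$. Conversely, if $u$ is reducible and $|u|<\mu$, then $v_1$ is reducible. So we may assume that the first step is not of type (C), and descents of type (C) are dealt with as soon as those of type (A) are.

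{\it 1st Case: there is a detour from $v=[f_1,g,h]$ to a reducible vertex $v'=[f,g,h']$.} By Lemma \ref{special}, $[g,h]$ is the minimal line of $v$. So every descent of type (A) also has a detour to $v'$. There is no descent of type (B), since $d_2=2<2d_3$. By the same lemma, a descent of type (D) contains the line $[f,g]$, so it is adjacent to $v'$.

{\it 2nd Case: the first step is of type (A) or (B).} By (i) and (ii), we may assume that $u$ is of type (D). Write $v=[f,g,h]$ with degrees $(s,2,\eta)$, where $[f,g]$ is the critical line contained in $u$.

If $\eta=s-1$, then for a suitable $c$ the vertex $[f,g,h-cg^{(s-1)/2}]$ is a strict descent of type (B). It is reducible by (i), and adjacent to $u$.

Otherwise $(f,g,h)$ is cuspidal. By Lemma \ref{lower}, $d_2$ is not a multiple of $d_3$, so the first step is of type (A). Hence $s\in\Gamma(g,h)$, and by (H) every vertex containing $[g,h]$ is reducible. Lemma \ref{top} now puts us in the first case.

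{\it 3rd Case: the first step is of type (D).} Write $v=[f,g,h]$ with degrees $(s,2,\eta)$, where $[f,g]$ is the critical line used. By (H), every vertex containing $[f,g]$ is reducible. If $\eta=s-1$, one of them is a strict descent of type (B), and we are in the second case. So assume that $(f,g,h)$ is cuspidal.

Let $h'\in h+\kk[f,g]$ be reduced, of degree $\eta'<\eta$, and put $v'=[f,g,h']$. By (H) and Lemma \ref{dead},
\begin{equation}\tag{$*$}
(f,g,h')\text{ is not a cuspidal system with }2\eta'\notin\ZZ .
\end{equation}
If $\eta\le\frac32$, then $(*)$ gives $\eta'\le1$. So $(f,g,h)$ is special and we are in the first case.

Suppose $\eta>\frac32$. We claim that every descent $u$ of type (A), (B) or (D) contains a line $[f+P(g),g]$ with $\deg P(g)<s$.
\begin{itemize}
\item In type (A), Lemma \ref{lower} gives $\theta(g,h)>s$. So the elements of $\kk[g,h]$ of degree at most $s$ lie in $\kk[g]+\kk h$, and the claim follows.
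\item In type (B) we must have $d_3=2$, and
\[
u=[f+ch,g,h-Q(g)]=[f+cQ(g),g,h-Q(g)],\qquad \deg Q(g)\le\eta .
\]
\item In type (D) the claim is Lemma \ref{unique}. Its exceptional situation is ruled out by $(*)$ and Lemma \ref{chartwo}.
\end{itemize}
The vertex $[f+P(g),g,h']$ has height less than $\mu$ and is adjacent to both $v'$ and $u$. So $u$ is reducible by (H), and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Put $D=\deg\Delta=\max(w_x+w_z,2w_y)$. In every characteristic, the vertex of $\mathcal N$ has type $(w_z+2D,\,w_z+D,\,w_z)$. These numbers are pairwise linearly independent over $\QQ$, so (R2)--(R4) fail. Moreover $d_1=2d_2-d_3$ does not lie in $\NN d_2+\NN d_3$, so (R1) fails. The vertex is therefore not reducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Let $v$ be a reducible vertex containing $z$. Then $d_3=w_z$ is the least positive degree. The unit $\delta$ of a special system is the degree of a nonconstant monomial, and the source of a detour has $d_3>\delta$. So there is no detour from $v$. A strict descent lowers the complementary degree of the common line, which therefore is not $w_z$. Hence that line contains $z$. Up to affine changes fixing $z$, the descent has the form $[f,z,h]\to[f,z,h-\Phi(f,z)]$. Theorem \ref{main} and induction on the length of the reduction give the result.
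\end{proof}

\section{Cuspidal systems}

In this section $(f,g,h)$ has degrees $(s,2,\eta)$ and $\theta=\theta(f,g)$. We write $\phi=f^2-c_0g^s-\cdots$ for the key of $(f,g)$. It is a relation with vector $(2,-s,0)$ and drop $2s-\theta$. If the degrees of $g$ and $h$ are commensurable, $\chi$ denotes the key of $(h,g)$. For a cuspidal system, $\eta>1$ and $\eta\notin\ZZ$.

\begin{Lemma}\label{lower}
Let $(f,g,h)$ be cuspidal. Neither of $\deg g$ and $\deg h$ is a multiple of the other. Unless $s=3$ and $\eta\in\{\frac43,\frac32\}$, we have $\theta(g,h)>s$ and $s\notin\Gamma(g,h)$.
\end{Lemma}

\begin{proof}
The first assertion is clear. Suppose $\theta(g,h)\le s$, and write $\eta=2b/a$ in lowest terms $b/a$, so that $a\ge3$. Corollary \ref{first}(a) gives $(a-1)\eta<s+2<\eta+4$. The only solutions are
\[
(s,\eta)=(3,\tfrac43),\quad(3,\tfrac32),\quad(3,\tfrac65),\quad(5,\tfrac{10}3).
\]
In the last two cases $\chi$ has vector $(0,3,-5)$ or $(0,5,-3)$. The cross product with the vector of $\phi$ is $(15,10,6)$ or $(15,6,10)$. The drops of $\phi$ and $\chi$ are at least $s+\frac12$ and $s$. Their sum exceeds $s+2+\eta$, contradicting Corollary \ref{two}.

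If $\theta(g,h)>s$ and $s\in\Gamma(g,h)$, then $s=2i+j\eta$. Here $j\le2$, and $j\ne0,1$. So $2\eta\le s$, which forces $(s,\eta)=(3,\frac32)$.
\end{proof}

\begin{Lemma}\label{unique}
Let $(f,g,h)$ be cuspidal with $\eta\ne\frac32$, and let $\psi\in\kk[g,h]$ have weight at most $s$. Then every critical line of $[f+\psi,g,h]$ has the form $[f+P(g),g]$ with $\deg P(g)<s$, unless the following \emph{exceptional situation} occurs: $\kk$ has characteristic $2$, $2\eta\in\ZZ$, and there is an element
\[
\rho=h^2+hQ_0(g)+fQ_1(g)+Q_2(g)
\]
with $\deg Q_0(g)<\eta$ and $\deg\rho\le\max(\theta,\eta)$.
\end{Lemma}

\begin{proof}
The element $\psi$ is a linear combination of powers of $g$, of $h$ and, if $\eta<\frac32$, of $h^2$. Its weight is less than $s$.

Suppose first that a critical line has degrees $s$ and $\eta$. Then $\eta=2s/s'$ with $s'\ge3$ odd, so $(s,s')=(3,5)$ or $(5,3)$. Its key is a relation with vector $(2,0,-s')$ and drop at least $2s-2$. This is independent of $\phi$, the cross product being $(ss',2s',2s)$. The drop of $\phi$ is at least $s+\frac12$, and again we contradict Corollary \ref{two}.

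So the line has degrees $s$ and $2$. After replacing $f$ by some $f+P(g)$, we may write it as $[\tilde f,\tilde g]$ with
\[
\tilde f=f+ah^2+ch,\qquad\tilde g=g+bh .
\]
Here $a=0$ unless $\eta<\frac32$, and $b=0$ unless $\eta<2$. We must show that $a=b=c=0$. Let $\tilde\phi$ be the key of $(\tilde f,\tilde g)$. It has the same top part as $\phi$, and degree at most $\eta$. Put $\rho=\tilde\phi-\phi$, so that $\deg\rho\le\max(\theta,\eta)<s$.

Suppose $(a,b)\ne(0,0)$, so that $s=3$ and $\eta<2$. Then $\rho$ is a linear combination of
\[
1,\ g,\ f,\ g^2,\ fg,\quad h,\ gh,\ fh,\ g^2h,\quad h^2,\ gh^2,\ fh^2,\quad h^3,\quad h^4 .
\]
The coefficient of $h^4$ is $a^2$. If $a=0$, the coefficient of $h^3$ is $-c_0b^3$. So $\wt\rho>3>\deg\rho$, and the top part of $\rho$ has more than one term. The table lists all coincidences of weight among the monomials which can occur, and the cross product of the resulting vector with $(2,-3,0)$.
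\[
\begin{array}{c|c|c|c}
\eta&\text{monomials}&\text{cross product}&\text{drop of $\rho$ at least}\\ \hline
5/4&fg,\ h^4&(12,8,5)&7/2\\
4/3&g^2,\ h^3\ \text{ or }\ g^2h,\ h^4&(9,6,4)&5/2\\
5/3&fg,\ h^3&(9,6,5)&5/2
\end{array}
\]
In each row $\rho$ is a relation independent of $\tilde\phi$, whose drop is at least $6-\eta$. Corollary \ref{two} says that the drop of $\rho$ is less than $2\eta-1\le\frac73$, a contradiction.

Hence $a=b=0$, and
\[
\rho=2cfh+c^2h^2+hQ_0(g)+fQ_1(g)+Q_2(g).
\]
If $c\ne0$, then $\wt\rho\ge2\eta>\deg\rho$, so the top part again has more than one term. As $\eta\notin\ZZ$ and $s$ is odd, it must consist of $h^2$ and a monomial not involving $h$. Thus $2\eta\in\ZZ$ and $\wt\rho=2\eta$. This gives $2c=0$ and $\deg Q_0(g)<\eta$, which is the exceptional situation.
\end{proof}

\begin{Lemma}\label{half}
Let $(f,g,h)$ be cuspidal with $\eta=\frac32$. Suppose $f=h^2+f'$, where $\sigma=\deg f'$ satisfies $\frac52<\sigma<3$. Then $\theta(g,h)>3$. Moreover, if $f_1\in f+\kk[g,h]$ has degree at most $3$, then $[f_1,g,h]$ has no critical line other than $[f,g]$.
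\end{Lemma}

\begin{proof}
We take weights with respect to the coordinate system $(f',g,h)$. Then $\phi$ has top part $h^4-c_0g^3$, vector $(0,3,-4)$ and drop at least $\frac92$. By Corollary \ref{two}, any relation independent of it has drop less than $\sigma-1<2$.

Among monomials of weight less than $6$, the only possible coincidence of weights is between $f'^2$ and $g^2h$, in weight $\frac{11}2$. It gives the cross product $(11,8,6)$, up to sign. Hence
\begin{equation}\label{small}
\wt\rho<6\quad\Longrightarrow\quad\deg\rho=\wt\rho\ \text{ or }\ \deg\rho>\tfrac72 .
\end{equation}
The element $\phi-\chi$ has weight less than $6$ and involves $f'^2$. So its degree exceeds $\frac72$, and therefore $\theta(g,h)=\deg\chi>3$.

It follows that $f_1-f'$ is a linear combination of $1,h,g,h^2$. If $h^2$ does not occur, the vertex has type $(\sigma,2,\frac32)$, which admits no critical line. Otherwise a critical line has the form $[\tilde f,\tilde g]$ with
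\[
\tilde f=h^2+\lambda f'+ch,\qquad\tilde g=g+bh .
\]
Let $\tilde\phi$ be its key. Then $\rho=\tilde\phi-\phi$ has weight less than $6$ and degree at most $\frac32$. By \eqref{small}, $\rho\in\kk+\kk h$. The coefficients of $f'^2$ and $f'h^2$ give $\lambda^2=1$ and $2\lambda=2$, so $\lambda=1$ in every characteristic. Thus $\tilde f=f+ch$. Now write $\rho$ in terms of $(f,g,h)$. The coefficient of $h^3$ gives $b=0$, and then that of $h^2$ gives $c=0$.
\end{proof}

\begin{Lemma}\label{special}
Let $(f,g,h)$ be special. Then it is cuspidal, $\theta=\eta$ and $\theta(g,h)>3$. If $f_1\in f+\kk[g,h]$ has degree at most $3$, then $[f_1,g,h]$ has type
\[
(3,2,\eta)\qquad\text{or}\qquad(\sigma,2,\tfrac32)\ \text{ with }\tfrac52<\sigma<3,
\]
and has no critical line other than $[f,g]$. In particular, detours lower the height.
\end{Lemma}

\begin{proof}
Put $\Phi=h-h'\in\kk[f,g]$, where $\deg h'\le1$. Since $1<\deg\Phi\le\frac32$, its standard expansion involves only $\phi$ and $1$. So $\theta=\eta$, and $\Phi$ has degree $2$ in $f$.

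Suppose $\eta=\frac32$, so that $n_2=2$. Scale $f$ to have the same leading term as $h^2$. The element $f-\Phi^2$ has degree $4$ in $f$, so Corollary \ref{first}(c) gives $\deg(f-\Phi^2)>\frac52$. On the other hand $\deg(h^2-\Phi^2)\le\frac52$. Hence $\frac52<\deg(f-h^2)<3$, and Lemma \ref{half} gives the result.

Suppose $\eta=\frac43$, so that $n_2=3$. Substituting $\Phi$ for $h$ in $\chi=h^3-\cdots$ gives an element of $\kk[f,g]$ of degree $6$ in $f$. By Corollary \ref{first}(c), its degree exceeds $\frac{11}3$. The substitution changes $\chi$ by an element of degree at most $4-\frac43+1=\frac{11}3$. Hence $\theta(g,h)>\frac{11}3$.

For all other $\eta<\frac32$, Lemma \ref{lower} gives $\theta(g,h)>3$. So whenever $\eta<\frac32$, the difference $f_1-f$ is a linear combination of $1,h,g,h^2$. Thus $\deg f_1=3$, and Lemma \ref{unique} applies.

Finally, the target of the detour has height at most $6$, and both listed types have height greater than $6$.
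\end{proof}

\begin{Lemma}\label{top}
Let $(f,g,h)$ be cuspidal with $s\in\Gamma(g,h)$. Suppose every vertex containing $[g,h]$ is reducible. Then $\eta=\frac32$, and there is a detour from $[f,g,h]$ to a reducible vertex.
\end{Lemma}

\begin{proof}
By Lemma \ref{lower}, $s=3$ and $\eta\in\{\frac43,\frac32\}$. The drop of $\phi$ is at least $\frac92$.

{\it 1st Case: $\eta=\frac43$.} A relation of weight $4$ with vector $(0,2,-3)$ is independent of $\phi$. By Corollary \ref{two}, its degree exceeds $4-(\frac{19}3-\frac92)=\frac{13}6$. This applies to $\chi$.

Consider Proposition \ref{keys} for the pair $(h,g)$, where $F_1=\frac23$. If $n_2=2$, then $\deg\chi\in\frac13\ZZ$, so $\deg\chi\ge\frac73$. Thus $F_2\ge3$ whenever $n_2$ is finite. The only standard monomials which can have degree at most $3$ are therefore $1,h,g,h^2,\chi$. Since $3\in\Gamma(g,h)$, we have $\deg\chi=3$.

A reduced element $f'\in f+\kk[g,h]$ is then also a relation of weight $4$ with vector $(0,2,-3)$. So $[f',g,h]$ has type $(\sigma,2,\frac43)$ with $\frac{13}6<\sigma<3$. Now (R1) fails as $f'$ is reduced, and the type excludes (R2)--(R4). This contradicts reducibility.

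{\it 2nd Case: $\eta=\frac32$.} Subtract from $f$ a linear combination of $h^2,g,h,1$ to obtain $f'$ of degree $\sigma<3$, with $\sigma\notin\{0,\frac32,2\}$. This is a relation of weight $3$ with vector $(1,0,-2)$, and the cross product with $(2,-3,0)$ is $(6,4,3)$. Corollary \ref{two} gives $\sigma>1$. The element $f'$ is reduced. Indeed $\theta(g,h)>\frac52$ by Corollary \ref{first}(a), and if $\sigma>\frac52$ then $\theta(g,h)>3$ by Lemma \ref{half}, after scaling $f$.

Put $v_1=[f',g,h]$. With respect to $(f',g,h)$, the relation $\phi$ has vector $(0,3,-4)$. It is independent of any relation with one of the vectors
\begin{equation}\label{vectors}
(2,0,-3),\qquad(3,-2,0),\qquad(4,0,-3),
\end{equation}
the cross products being $(9,8,6)$, $(8,12,9)$ and $(9,16,12)$ up to sign. By Corollary \ref{two}, such a relation has drop less than $\sigma-1<2$. We check the four properties for $v_1$.

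Property (R2) fails because $1<d_3<d_2\le2$.

A critical line would require $\sigma=\frac94$ or $\sigma=\frac43$. Its key would have the first or second vector in \eqref{vectors}, and drop at least $\frac52$. So (R3) fails.

If $\sigma>2$, then (R1) fails because $f'$ is reduced. If $\sigma<2$, then (R1) means $2\in\Gamma(f',h)$, which requires $\theta(f',h)\le2$. Write $\sigma=\frac32\cdot\frac ba$ with $a,b$ coprime. Corollary \ref{first}(a) gives $(a-1)\sigma<\frac72$, and with $1<\sigma<2$ this leaves only $\sigma=\frac98$. The key of $(f',h)$ then has vector $(4,0,-3)$ and drop at least $\frac52$. So (R1) fails.

Hence there is a detour from $v_1$ to a reducible vertex. Let $(f^*,g^*,h^*)$ be its special system. Suppose $\sigma<2$. Then $d_1/d_2<\frac32$, so Lemma \ref{special} gives $d_2/d_3=\frac43$, that is, $\sigma=\frac98$. By the same lemma, $f^*$ is a nonzero multiple of $h^{*2}$ plus an element of $v_1$. The key of $(f^*,g^*)$ is thus a relation with vector $(4,0,-3)$, weight $\frac92$ and degree $\frac98$, which is impossible.

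So $\sigma>2$, and $[g^*,h^*]=[g,h]$ with $\deg g^*=2$. As $\deg f=3$, the same special system gives a detour from $[f,g,h]$.
\end{proof}

\begin{Lemma}\label{dead}
Let $(f,g,h)$ be cuspidal, with $2\eta\notin\ZZ$ and $\eta\notin\Gamma(f,g)$. Then $v=[f,g,h]$ and the vertices adjacent to it are not all reducible.
\end{Lemma}

\begin{proof}
Suppose they are. Lemma \ref{top} excludes (R1) for $v$, and Lemma \ref{lower} excludes (R2). By Lemma \ref{unique}, every critical line of $v$ generates $\kk[f,g]$ and has complementary degree $\eta$. This excludes (R3).

So there is a detour from $v$, with special system $(f^*,g^*,h^*)$ and $[g^*,h^*]=[g,h]$. For the second type in Lemma \ref{special} we would need $d_2/d_3=\frac43$ and $d_1/d_2>\frac54$. The first condition forces $(s,\eta)=(3,\frac83)$, which violates the second.

Hence $\deg f^*=s$ and $\theta(g,h)>s$. Up to a scalar, $f^*=f+\psi$ with $\psi\in\kk[g,h]$ of weight at most $s$. The line $[f^*,g^*]$ is critical in $[f^*,g,h]$, so by Lemma \ref{unique} it generates $\kk[f,g]$ and $\deg h^*=\eta$. But $\deg h^*\in\Gamma(f^*,g^*)$, a contradiction.
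\end{proof}

It remains to deal with the exceptional situation in characteristic $2$.

\begin{Lemma}\label{chartwo}
Let $(f,g,h)$ be cuspidal with $\theta\le\eta$ and $\eta\ne\frac32$, and suppose the exceptional situation of Lemma \ref{unique} occurs. Let $h'\in h+\kk[f,g]$ be reduced, of degree $\eta'<\eta$. Then $(f,g,h')$ is cuspidal and $2\eta'\notin\ZZ$.
\end{Lemma}

\begin{proof}
We have $\eta=s-\frac12$, or $\eta=s-\frac32$ and $s\ge5$. Put $\Phi=h-h'\in\kk[f,g]$, which has degree $\eta$.

If $n_2<\infty$, then $F_2=s-2+(n_2-1)\theta\ge s-\frac12$. This follows from $\theta>s-2$, together with $\theta\ge s-\frac32$ when $n_2=2$. So the standard expansion of $\Phi$ involves no $g_i$ with $i\ge3$. It involves only powers of $g$ and the elements $\phi$ and $\phi^2$. Hence $\eta=j\theta$ with $j\in\{1,2\}$, and $\Phi$ has degree $2j$ in $f$. It follows that $n_2=2j$ and $F_2\ge s-2+\eta$.

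Substituting $\Phi$ for $h$ in $\rho$ gives an element $\Psi\in\kk[f,g]$ of degree $4j=2n_2$ in $f$. By Corollary \ref{first}(c), $\deg\Psi>s-2+\eta$. As $\deg\rho\le\eta$, the element
\[
\rho-\Psi=h'^2+h'Q_0(g)
\]
also has degree greater than $s-2+\eta$. Recall that $\deg Q_0(g)<\eta$, and that this degree is even if $Q_0\ne0$.

If $\eta=s-\frac12$, we obtain $s-\frac32<\eta'<s-\frac12$, and $\eta'\ne s-1$ because $h'$ is reduced. If $\eta=s-\frac32$, we obtain $s-\frac74<\eta'<s-\frac32$. In both cases $2\eta'\notin\ZZ$, $\eta'>\frac32$ and $\theta\le s-\frac12$, as required.
\end{proof}

\end{document}
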